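\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{definition}
\newtheorem{rek}[thm]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\uh}{\mathbb{H}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\hkn}{H_k^\ast(N)}
\newcommand{\Cq}{\mathcal{C}_q}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\tG}{\widetilde{G}}
\newcommand{\tf}{\widetilde{f}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\mean}{\operatorname{mean}}
\newcommand{\disc}{\operatorname{disc}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\av}[1]{\left\langle #1\right\rangle}
\newcommand{\dd}{\,{\rm d}}

\numberwithin{equation}{section}

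\begin{document}

\title{Minimal vanishing in orthogonal families of prime level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Katz--Sarnak conjectures predict that almost every member of an orthogonal family of $L$-functions vanishes at the central point to the least order permitted by its sign. For newforms of fixed weight and prime level $N\to\infty$, only positive proportions have been known, even under GRH. We prove the full prediction, unconditionally, for the orthogonal families obtained by twisting these newforms by one ring class character $\chi$ of an imaginary quadratic field. The result holds for almost all $\chi$ whose conductor is a prime $q$, where $q$ is at most a small power of $N$ and need only grow faster than every power of $\log N$. We treat every even weight when the sign is $+1$, and weight $2$ when it is $-1$. As an application we find the asymptotic size of the analytic rank of $J_0(N)$ over the corresponding ring class fields. The proof shows that the average of the central value, or derivative, over Galois conjugates of $\chi$ is close to a positive Euler product for almost every newform. The untwisted family remains open.
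\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Fix an even integer $k\ge2$ and let $N$ be a prime. We write $\hkn$ for the set of normalized newforms
\begin{equation}
f(z)\ =\ \sum_{n\ge1}a_f(n)e(nz),\qquad a_f(n)\ =\ \lambda_f(n)n^{(k-1)/2},
\end{equation}
of weight $k$ on $\Gamma_0(N)$, so that $|\hkn|\sim(k-1)N/12$. All forms receive the same weight in our averages and proportions:
\begin{equation}
\av{T(f)}\ :=\ \frac1{|\hkn|}\sum_{f\in\hkn}T(f).
\end{equation}

According to Katz and Sarnak \cite{KS}, the low lying zeros of $L(s,f)$ are modeled by ${\rm SO(even)}$ or ${\rm SO(odd)}$, depending on the sign of the functional equation. The main arithmetic consequence would be that $L(\frac12,f)\ne0$ for $100\%$ of the even forms and $L'(\frac12,f)\ne0$ for $100\%$ of the odd forms. Mollifiers give the proportions $\frac12$ and $\frac78$ \cite{IS,KMV1}. Under GRH, the one-level density theorem of Iwaniec, Luo and Sarnak \cite{ILS} gives a little more than $\frac9{16}$ and $\frac{15}{16}$. By averaging over the level as well, Chandee, Li and Milinovich \cite{CLM} reach $69.8\%$ and $97.8\%$, again under GRH. Hughes and Miller \cite{HM} computed the higher centered moments of the one-level density, and deduced under GRH that vanishing to order $r$ has probability $O_n(r^{-n})$; see \cite{Coh} for larger support and \cite{HBM} for exponential decay in $r$. None of these results shows that any given order of vanishing has probability zero. To obtain that from densities or mollifiers one would need test functions of unbounded support, or mollifiers longer than any power of $N$.

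In this paper we prove that excess vanishing has probability zero in a class of orthogonal families indexed by the same set $\hkn$. Fix an imaginary quadratic field $K$ of discriminant $-D$, with quadratic character $\eta$. For a prime $q\nmid 2DN$ let $\Cq$ be the ring class group of conductor $q$, of order $h(q)\asymp q$. For a character $\chi$ of $\Cq$, let $L(s,f,\chi)$ be the Rankin--Selberg convolution of $f$ with the theta series of $\chi$; these are the $L$-functions of the Gross--Zagier formula. The sign of the functional equation is $(-1)^\nu$, where
\begin{equation}
\nu\ =\ \begin{cases}0&\text{if $N$ is inert in $K$,}\\ 1&\text{if $N$ splits in $K$.}\end{cases}
\end{equation}
When $\chi^2\ne1$, the family $\{L(s,f,\chi):f\in\hkn\}$ has orthogonal symmetry (see \cite{DM}), of expected type ${\rm SO(even)}$ if $\nu=0$ and ${\rm SO(odd)}$ if $\nu=1$. The prediction is therefore that $100\%$ of its members vanish to order exactly $\nu$. Kowalski, Michel and VanderKam \cite[Theorem 1.7]{KMV2} obtained a positive proportion for families of this kind, with the twisting form fixed and subject to some restrictions. Our main result is the following.

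\begin{thm}\label{thm:main}
Fix $K$, $k$ and $B\ge1$. Let $N$ be a sufficiently large prime, and if $N$ splits in $K$ assume that $k=2$. Let
\begin{equation}\label{eq:range}
(\log N)^{40(B+8)}\ \le\ Q\ \le\ N^{1/100}.
\end{equation}
Then all primes $q\in(Q,2Q]$, apart from a proportion $O(\log\log N/\log Q)$, have the following property. For all $f\in\hkn$, apart from a proportion $O((\log N)^{-B})$, we have
\begin{equation}
\ord_{s=1/2}L(s,f,\chi)\ =\ \nu
\end{equation}
simultaneously for every character $\chi$ of $\Cq$ of order at least $Q^{2/3}$. The implied constants depend only on $K$, $k$ and $B$.
\end{thm}

No unproved hypothesis is used. Only $O(Q^{2/3+\epsilon})$ characters of $\Cq$ have order less than $Q^{2/3}$ (see \S\ref{sec:notation}), so we obtain

\begin{cor}\label{cor:density}
Let $N\to\infty$ through the primes, with $k=2$ whenever $N$ splits in $K$. Let $Q=Q(N)\le N^{1/100}$ satisfy $\log Q/\log\log N\to\infty$. For $100\%$ of the ring class characters $\chi$ of $K$ of prime conductor in $(Q,2Q]$, the family $\{L(s,f,\chi):f\in\hkn\}$ has the predicted behavior: $L(\frac12,f,\chi)\ne0$ for $100\%$ of $f$ if $N$ is inert, and $L'(\frac12,f,\chi)\ne0$ for $100\%$ of $f$ if $N$ splits.
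\end{cor}

One may take, for instance, $Q=(\log N)^{\log\log\log N}$. The conductor of $L(s,f,\chi)$ is then $N^{2+o(1)}$, so this is a theorem in the level aspect.

In weight $2$ the theorem determines the analytic rank of the modular Jacobian over the ring class field $K[q]$ asymptotically.

\begin{cor}\label{cor:rank}
Let $k=2$, and let $N$, $Q$ and a non-exceptional prime $q$ be as in Theorem \ref{thm:main}. The analytic rank of $J_0(N)$ over $K[q]$ is
\begin{equation}
\left(\nu+O\big((\log N)^{1-B}\big)\right)\,[K[q]:K]\,\dim J_0(N).
\end{equation}
If $N$ splits in $K$, the rank of $J_0(N)(K[q])$ is at least $\left(1-O((\log N)^{-B})\right)[K[q]:K]\dim J_0(N)$.
\end{cor}

\begin{rek}\label{rek:limits}
We do not settle the corresponding question for $L(s,f)$ itself, nor for a character $\chi$ that stays fixed as $N\to\infty$. The argument needs $\chi$ to have many Galois conjugates. It also gives no lower bound for an individual nonzero value, and it does not enlarge the support in any density theorem.
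\end{rek}

The idea of proving non-vanishing by averaging over the Galois conjugates of a character is due to Rohrlich \cite{Ro}; Chinta \cite{Ch} carried it out for Dirichlet characters of prime conductor. For ring class and class group characters see Vatsal \cite{Va}, Cornut \cite{Co}, Templier \cite{Te} and Van Order \cite{VO}. In these works $f$ is fixed, and the conductor of the twist is large in terms of $N$. We are at the other extreme. The central value is a sum of about $Nq^2$ terms, and the $O(q)$ conjugates of $\chi$ are far too few to evaluate their average for a given $f$. We estimate instead the mean square, over $f$, of the difference between this average and its expected main term.

Two difficulties arise. First, we may only use automorphisms fixing the Hecke field of $f$, and the degree of this field may be of order $N$, much larger than $q$. We use a discriminant bound to show that only $O(\log N)$ primes ramify in its maximal abelian subfield. Bounds of this type for Hecke algebras and Hecke fields are known \cite{Ul,KMRX}.

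Second, the large sieve inequality loses a factor $q^2$ on a sum of length $Nq^2$, while averaging over conjugates gains at most a factor $q$. The next theorem removes the loss. Put $M=Dq^2$ and
\begin{equation}\label{eq:kappa}
\kappa(t)\ =\ \frac{(4\pi t)^{k/2}e^{-4\pi t}}{\Gamma(k/2)}.
\end{equation}
To a cusp form $G(z)=\sum\rho(n)e(nz)$ of weight one we attach the sums
\begin{equation}\label{eq:Ff}
F_f(y)\ =\ \sum_{n\ge1}\frac{\lambda_f(n)\rho(n)}{\sqrt n}\,\kappa(ny),
\end{equation}
which have length about $1/y$. Below, $\|G\|$ is the Petersson norm with respect to the hyperbolic measure of total mass one.

\begin{thm}\label{thm:meansquare}
Let $q\nmid 2D$ be a prime with $q\le2N^{1/100}$, and let $G$ lie in the new subspace of $S_1(\Gamma_0(M),\eta)$ and have real coefficients. Let $N^{1/2}\le X\le N^{3/2}$, and let $\omega$ be a measurable real function supported in $[\frac1{2X},\frac1X]$ with $|\omega|\le1$. Then
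\begin{equation}
\av{\left|\int_0^\infty F_f(y)\,\omega(y)\frac{\dd y}y\right|^2}\ \ll_{K,k}\ (\log N)^3\left(1+\frac X{NM}\right)^2\|G\|^2.
\end{equation}
\end{thm}

For a single newform $G$, second moment bounds with both levels varying have been obtained from shifted convolution sums \cite{HoMu,Ye}. We need the bound for linear combinations of newforms, with the factor $\|G\|^2$ and with only logarithmic losses. Our proof follows the method of Venkatesh \cite{Ve} and Michel--Venkatesh \cite{MV}, which combines Bessel's inequality with the equidistribution of Hecke correspondences. The correct power of $q$ then comes from a lower bound for the dimensions of representations of $\SL_2(\Z/q^2\Z)$, used as in \cite{SX,Go}.

We collect the facts we need about $L(s,f,\chi)$ and about Hecke fields in \S\ref{sec:prelim}. Theorem \ref{thm:meansquare} is proved in \S\ref{sec:meansquare}, Theorem \ref{thm:main} in \S\ref{sec:main}, and Corollary \ref{cor:rank} in \S\ref{sec:rank}. Three auxiliary estimates used in \S\ref{sec:meansquare} are proved in the appendices.

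\section{Number Theory Preliminaries}\label{sec:prelim}

\subsection{Notation}\label{sec:notation}

Implied constants may depend on $K$, $k$, $B$ and $\epsilon$, and $N$ is large in terms of these. We always have $q\le2N^{1/100}$, so $M\ll N^{1/50}$. We write $\tau$ for the divisor function, $\varphi$ for Euler's function, $h_K$ for the class number of $K$, and $|\fa|$ for the norm of an integral ideal $\fa$.

\begin{defi}[Ring Class Group]
The group $\Cq$ is the group of fractional ideals of $K$ prime to $q$, modulo the subgroup generated by the principal ideals $(\alpha)$ with $\alpha\in\Z+q\mathcal O_K$ prime to $q$.
\end{defi}

The kernel of the map from $\Cq$ onto the class group of $K$ is a quotient of the cyclic group $(\mathcal O_K/q)^\times/(\Z/q)^\times$, and
\begin{equation}\label{eq:hq}
h(q)\ =\ \frac{2h_K\,(q-\eta(q))}{|\mathcal O_K^\times|};
\end{equation}
see \cite[\S7]{Cox}. Thus $\Cq$ has a cyclic subgroup of index $h_K$, and at most $h_Km$ of its characters have order $m$. Summing over $m\mid h(q)$ shows that $O(Q^{2/3+\epsilon})$ characters have order less than $Q^{2/3}$ when $q\in(Q,2Q]$. It also shows that the character group has at most $\sum_{m\mid h(q)}h_Km/\varphi(m)\ll q^\epsilon$ cyclic subgroups.

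\begin{defi}[Theta Series]
For a character $\chi$ of $\Cq$ of order greater than $2h_K$, let
\begin{equation}
\theta_\chi(z)\ =\ \sum_{(\fa,q)=1}\chi(\fa)e(|\fa|z)\ =\ \sum_{n\ge1}r_\chi(n)e(nz).
\end{equation}
\end{defi}

Such a $\chi$ has conductor exactly $q$, and $\chi^2\ne1$. Hence $\theta_\chi$ is a newform in $S_1(\Gamma_0(M),\eta)$. Its coefficients are real because $\chi(\bar\fa)=\overline{\chi(\fa)}$, and $\theta_\chi=\theta_{\chi'}$ only if $\chi'=\chi^{\pm1}$. We have
\begin{equation}\label{eq:Lseries}
L(s,f,\chi)\ =\ L^{(qN)}(2s,\eta)\sum_{n\ge1}\frac{\lambda_f(n)r_\chi(n)}{n^s},
\end{equation}
where the superscript removes the Euler factors at $q$ and $N$. The function
\begin{equation}
\Lambda(s,f,\chi)\ =\ \left(\frac{NM}{4\pi^2}\right)^s\Gamma\left(s+\frac{k-1}2\right)^2L(s,f,\chi)
\end{equation}
is entire, and $\Lambda(s,f,\chi)=(-1)^\nu\Lambda(1-s,f,\chi)$; see \cite{GZ,KMV2}.

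\begin{defi}[Inner Products]
For $g=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ of positive determinant and a function $\Phi$ on $\uh$, the action of weight $w$ is
\begin{equation}
(\Phi|g)(z)\ =\ \left(\frac{cz+d}{|cz+d|}\right)^{-w}\Phi(gz).
\end{equation}
If $A$ is invariant of weight $0$ under a subgroup $\Gamma$ of finite index in $\SL_2(\Z)$, then $\mean(A)$ is its average over $\Gamma\backslash\uh$ for the hyperbolic measure; this does not depend on $\Gamma$. We put $(\Phi,\Psi)=\mean(\Phi\overline\Psi)$ and $\|\Phi\|^2=(\Phi,\Phi)$. For a holomorphic cusp form $G$ of weight $w$ we put $\tG=y^{w/2}G$ and $\|G\|=\|\tG\|$.
\end{defi}

\subsection{Fourier coefficients}

We use Deligne's bound $|\lambda_f(n)|\le\tau(n)$ freely.

\begin{lem}\label{lem:norms}
We have $\|f\|^2\ll(\log N)^3$ for $f\in\hkn$, and $\|\theta_\chi\|^2\ll(\log q)^2$.
\end{lem}

\begin{proof}
By the Rankin--Selberg method these are constant multiples of the residues at $s=1$ of $\sum\lambda_f(n)^2n^{-s}$ and $\sum r_\chi(n)^2n^{-s}$, the constants depending only on the weight. Apart from $O(1)$ bounded Euler factors, the two series are $\zeta(s)L(s,{\rm sym}^2f)/\zeta(2s)$ and $\zeta_K(s)L(s,\chi^2)/\zeta(2s)$. Now apply the standard bounds $L(1,{\rm sym}^2f)\ll(\log N)^3$ and $L(1,\chi^2)\ll(\log q)^2$.
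\end{proof}

\begin{lem}\label{lem:sieve}
For any complex numbers $c_n$,
\begin{equation}
\av{\Big|\sum_{n\le N^{3/5}}c_n\lambda_f(n)\Big|^2}\ \ll\ (\log N)^3\sum_{n\le N^{3/5}}|c_n|^2.
\end{equation}
\end{lem}

\begin{proof}
By Lemma \ref{lem:norms}, the weight of $f$ in the Petersson formula is $\gg N^{-1}(\log N)^{-3}$. Insert these weights and extend $\hkn$ to an orthogonal basis of $S_k(\Gamma_0(N))$. By Weil's bound and $J_{k-1}(x)\ll x$, the geometric side of the Petersson formula is $\delta_{m,n}+O(\sqrt{mn}\,N^{-3/2+\epsilon})$ for $m,n<N$. The error terms contribute $O(N^{6/5-3/2+\epsilon}\sum|c_n|^2)$ by the Cauchy--Schwarz inequality.
\end{proof}

\subsection{Galois conjugates and Hecke fields}

Let $K_f$ be the number field generated by the algebraic integers $a_f(n)$. For $\sigma\in{\rm Aut}(\C)$ the conjugate $f^\sigma$ again lies in $\hkn$.

\begin{lem}\label{lem:galois}
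Let $\chi$ have order greater than $2h_K$, and let $k=2$ if $\nu=1$. If $\sigma\in{\rm Aut}(\C)$ fixes $K_f$, then $L^{(\nu)}(\frac12,f,\chi)=0$ if and only if $L^{(\nu)}(\frac12,f,\chi^\sigma)=0$.
\end{lem}

\begin{proof}
Suppose $\nu=0$. For a form $g=\sum b(n)e(nz)$ of weight $l<k$, let $\mathcal D(s,f,g)$ be the continuation of $\sum a_f(n)b(n)n^{-s}$. Shimura \cite[Theorem 3]{Sh} proved that, for integers $m$ with $\frac{k+l-2}2<m<k$, the quotient of $\mathcal D(m,f,g)$ by $\pi^k\|f\|^2$ is carried by $\sigma$ to the same quotient for $f^\sigma$ and $g^\sigma$. Take $g=\theta_\chi$, $l=1$ and $m=k/2$. By \eqref{eq:Lseries}, $L(\frac12,f,\chi)$ is a nonzero multiple of $\mathcal D(k/2,f,\theta_\chi)$.

Suppose $\nu=1$ and $k=2$. Let $P\in J_0(N)(K[q])$ be a Heegner point of conductor $q$. Let $P_{f,\chi}$ be its projection to the subspace of $J_0(N)(K[q])\otimes\C$ on which the Hecke algebra acts through $f$ and ${\rm Gal}(K[q]/K)=\Cq$ acts through $\chi$. The Gross--Zagier formula \cite{GZ}, extended to ring class characters in \cite{Zh,YZZ}, expresses $L'(\frac12,f,\chi)$ as a nonzero multiple of the N\'eron--Tate height of $P_{f,\chi}$. Hence
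\begin{equation}\label{eq:GZ}
L'(\tfrac12,f,\chi)\ne0\quad\Longleftrightarrow\quad P_{f,\chi}\ne0.
\end{equation}
Letting $\sigma$ act on the factor $\C$ sends $P_{f,\chi}$ to $P_{f^\sigma,\chi^\sigma}=P_{f,\chi^\sigma}$.
\end{proof}

\begin{lem}\label{lem:hecke}
Let $E_f$ be the largest subfield of $K_f$ that is abelian over $\Q$, and let $S_f$ be the set of primes ramified in $E_f$. Then $\sum_{\ell\in S_f}\log\ell\ll\log N$ for every $f\in\hkn$.
\end{lem}

\begin{proof}
Let $d=[K_f:\Q]$, so that $d\le|\hkn|\ll N$. The numbers $a_f(n)$ with $n\le k(N+1)/12$ span $K_f$ over $\Q$. Indeed, if they did not, some $c\in K_f^\times$ would satisfy ${\rm Tr}(c\,a_f(n))=0$ for all these $n$. Then $\sum_\sigma\sigma(c)f^\sigma$, summed over the embeddings of $K_f$, would be a nonzero form of weight $k$ on $\Gamma_0(N)$ vanishing at $\infty$ to order greater than $k(N+1)/12$. The valence formula forbids this.

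Choose a basis $a_f(n_1),\dots,a_f(n_d)$ from among these algebraic integers. All their conjugates are $O(N^k)$, so Hadamard's inequality gives
\begin{equation}
|\disc K_f|\ \le\ \left|\det\big(\sigma(a_f(n_j))\big)_{\sigma,j}\right|^2\ \le\ N^{O(d)}.
\end{equation}
As $E_f$ is Galois over $\Q$, each $\ell\in S_f$ divides $\disc E_f$ to a power at least $\frac12[E_f:\Q]$. Therefore
\[
\prod_{\ell\in S_f}\ell^{1/2}\ \le\ |\disc E_f|^{1/[E_f:\Q]}\ \le\ |\disc K_f|^{1/d}\ \le\ N^{O(1)}.\qedhere
\]
\end{proof}

\subsection{An integral for the central value}

Put $\mathcal L=L^{(qN)}(1,\eta)(\log NM)^\nu$, so that $\mathcal L\asymp(\log N)^\nu$.

\begin{lem}\label{lem:integral}
There is a real function $V$, independent of $f$ and $\chi$, such that
\begin{equation}\label{eq:integral}
\frac{L^{(\nu)}(\frac12,f,\chi)}{2\mathcal L}\ =\ \int_0^\infty\sum_{n\ge1}\frac{\lambda_f(n)r_\chi(n)}{\sqrt n}\,\kappa(ny)\,V(y)\frac{\dd y}y
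\end{equation}
whenever $\chi$ has order greater than $2h_K$. It satisfies
\begin{align}
V(y)\ &\ll\ \min\left(1,(NMy)^{10}\right)&&\text{for }0<y\le1,\label{eq:V1}\\
V(y)\ &=\ 1+O\left(\frac{1+|\log y|}{\log N}\right)&&\text{for }y\ge N^{-1/2}.\label{eq:V2}
\end{align}
\end{lem}

\begin{proof}
Let $V(y)=U(NMy)/\mathcal L$, where
\begin{equation}
U(t)\ =\ \frac1{2\pi i}\int_{(2)}L^{(qN)}(1+2u,\eta)\,\frac{\Gamma(k/2+u)}{\Gamma(k/2)}\left(\frac t\pi\right)^u\frac{\dd u}{u^{\nu+1}}.
\end{equation}
Shifting the contour and applying the functional equation gives
\begin{equation}
\Lambda^{(\nu)}(\tfrac12,f,\chi)\ =\ \frac2{2\pi i}\int_{(2)}\Lambda(\tfrac12+u,f,\chi)\frac{\dd u}{u^{\nu+1}}.
\end{equation}
The left side is $(NM/4\pi^2)^{1/2}\Gamma(k/2)^2L^{(\nu)}(\frac12,f,\chi)$, since $L(\frac12,f,\chi)=0$ when $\nu=1$. On the right insert \eqref{eq:Lseries} and
\begin{equation}\label{eq:mellin}
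\int_0^\infty\kappa(ny)\,y^u\frac{\dd y}y\ =\ (4\pi n)^{-u}\,\frac{\Gamma(k/2+u)}{\Gamma(k/2)}.
\end{equation}
Everything converges absolutely, and \eqref{eq:integral} follows.

Moving the contour in $U$ to $\operatorname{Re}u=10$ gives $U(t)\ll t^{10}$. For $t\ge1$, moving it to $\operatorname{Re}u=-\frac14$ gives $U(t)=L^{(qN)}(1,\eta)(\log t)^\nu+O(\nu+t^{-1/4})$. These two estimates imply \eqref{eq:V1} and \eqref{eq:V2}.
\end{proof}

\section{Going Beyond the Large Sieve: Proof of Theorem \ref{thm:meansquare}}\label{sec:meansquare}

In \S\ref{sec:unfold} we write the sum as the inner product of $f$ with a product $\tG(z)H(Nz)$, in which both $G$ and $H$ have level $M$. In \S\ref{sec:bessel} we reduce the theorem to a bound for the projection of this product to level $N$, and in \S\ref{sec:separate} we prove that bound. Throughout we put $Z=X/(NM)$, so that $Z\ge N^{-1/2}M^{-1}$.

\subsection{Unfolding}\label{sec:unfold}

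Define $\psi$ by $\psi(Ny)=(Xy)^{1/2}\omega(y)$. Then $|\psi|\le1$, and $\psi$ is supported in $[\frac1{2MZ},\frac1{MZ}]$. Consider the incomplete Eisenstein series
\begin{equation}\label{eq:H}
H(z)\ =\ \frac12\sum_{\substack{(c,d)=1\\M\mid c}}\eta(d)\left(\frac{cz+d}{|cz+d|}\right)^{1-k}\psi\left(\frac y{|cz+d|^2}\right).
\end{equation}
It has weight $k-1$ and character $\eta$ on $\Gamma_0(M)$.

The points $cz+d$ that contribute are primitive vectors of the lattice $\Z Mz+\Z$, of covolume $My$, and they lie in the disc of radius $(2MZy)^{1/2}$ about $0$. A plane lattice of covolume $\Delta$ has $O(1+r^2/\Delta)$ primitive vectors of length at most $r$. So \eqref{eq:H} has $O(1+Z)$ nonzero terms. Unfolding shows that the integral of $|H|$ over $\Gamma_0(M)\backslash\uh$ is at most $\int|\psi(y)|y^{-2}\dd y\le MZ$, and this surface has area $\asymp M$. Hence
\begin{equation}\label{eq:Hbounds}
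\sup|H|\ \ll\ 1+Z,\qquad\|H\|^2\ \ll\ (1+Z)Z.
\end{equation}

The function $\Phi(z)=\tG(z)H(Nz)$ is invariant of weight $k$ under $\Gamma_0(NM)$. Write $H(Nz)=H_1(z)+H_2(z)$, where $H_1$ collects the terms with $N\nmid d$. For these terms $(cN,d)$ runs over the bottom rows of $\Gamma_0(NM)$. Thus $H_1$ is the incomplete Eisenstein series of level $NM$ formed from $\psi(Ny)$, and unfolding gives
\begin{align}
{\rm area}(\Gamma_0(NM)\backslash\uh)\cdot(\tf,\tG H_1)\ &=\ \int_0^\infty\!\!\int_0^1\tf(z)\overline{\tG(z)}\,\psi(Ny)\frac{\dd x\dd y}{y^2}\nonumber\\
&=\ \frac{\Gamma(k/2)}{(4\pi)^{k/2}}\,X^{1/2}\int_0^\infty F_f(y)\,\omega(y)\frac{\dd y}y.\label{eq:unfold}
\end{align}

In a term of $H_2$ we have $d=Nd'$. The argument of $\psi$ is then $\im(\gamma z)/N$, where $\gamma\in\Gamma_0(M)$ has bottom row $(c,d')$. The term vanishes unless $\im(\gamma z)\ge N^2/(2X)\ge\frac12N^{1/2}$. In that case $|\tG(z)|=|\tG(\gamma z)|\ll N^{-10}\|G\|$ by Lemma \ref{lem:sup}. Therefore
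\begin{equation}\label{eq:H2}
\|\Phi-\tG H_1\|\ \ll\ N^{-10}(1+Z)\|G\|.
\end{equation}

\subsection{Applying Bessel's Inequality}\label{sec:bessel}

The group $\Gamma'=\Gamma_0(N)\cap\Gamma(M)$ is normal in $\Gamma_0(N)$, and reduction modulo $M$ identifies the quotient with $\mathcal G=\SL_2(\Z/M\Z)$. Let $\mathcal P$ denote averaging over $\mathcal G$. It is the orthogonal projection from $\Gamma'$-invariant functions of weight $k$ to $\Gamma_0(N)$-invariant ones.

The functions $\tf$ are $\Gamma_0(N)$-invariant and pairwise orthogonal. By Bessel's inequality and Lemma \ref{lem:norms},
\begin{equation}
\sum_{f\in\hkn}|(\tf,\tG H_1)|^2\ \ll\ (\log N)^3\,\|\mathcal P(\tG H_1)\|^2.
\end{equation}
The area in \eqref{eq:unfold} is $\asymp NM$, and $(NM)^2/(NX)=M/Z$. Thus
\begin{equation}
\av{\left|\int_0^\infty F_f(y)\,\omega(y)\frac{\dd y}y\right|^2}\ \ll\ (\log N)^3\,\frac MZ\,\|\mathcal P(\tG H_1)\|^2.
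\end{equation}
In view of \eqref{eq:H2}, Theorem \ref{thm:meansquare} follows from the next lemma.

\subsection{Separating the Two Factors}\label{sec:separate}

\begin{lem}\label{lem:projection}
We have $\|\mathcal P\Phi\|^2\ll(1+Z)^2ZM^{-1}\|G\|^2$.
\end{lem}

\begin{proof}
For $\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in\Gamma_0(N)$ put $\gamma'=\left(\begin{smallmatrix}a&Nb\\c/N&d\end{smallmatrix}\right)\in\SL_2(\Z)$. The map $\gamma\mapsto\gamma'$ is conjugation by $\left(\begin{smallmatrix}N&0\\0&1\end{smallmatrix}\right)$, so it induces an automorphism of $\mathcal G$, and
\begin{equation}
(\Phi|\gamma)(z)\ =\ (\tG|\gamma)(z)\cdot(H|\gamma')(Nz).
\end{equation}
Let $A_\gamma=(\tG|\gamma)\overline{\tG}$ and $A_\gamma^\ast=(H|\gamma')\overline H$. These are bounded functions on $\Gamma(M)\backslash\uh$, and
\begin{equation}
\|\mathcal P\Phi\|^2\ =\ \frac1{|\mathcal G|}\sum_{\gamma\in\mathcal G}(\Phi|\gamma,\Phi)\ =\ \frac1{|\mathcal G|}\sum_{\gamma\in\mathcal G}\mean\big(A_\gamma(z)A_\gamma^\ast(Nz)\big).
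\end{equation}
Lemma \ref{lem:sup} gives $\|A_\gamma\|\ll M^{3/2}\|G\|^2$, and \eqref{eq:Hbounds} gives $\|A_\gamma^\ast\|\ll(1+Z)^{3/2}Z^{1/2}$. By Lemma \ref{lem:mixing},
\begin{equation}\label{eq:separated}
\|\mathcal P\Phi\|^2\ =\ \frac1{|\mathcal G|}\sum_{\gamma\in\mathcal G}(\tG|\gamma,\tG)\,(H|\gamma',H)+O\left(N^{-25/64}M^{3/2}(1+Z)^2Z^{1/2}\|G\|^2\right).
\end{equation}

The function $\gamma\mapsto(H|\gamma',H)$ is a diagonal matrix coefficient of a unitary representation of $\mathcal G$. By Lemma \ref{lem:quasirandom} and \eqref{eq:Hbounds}, the first term of \eqref{eq:separated} is
\begin{equation}
\ll\ q^{-2}\|G\|^2\|H\|^2\ \ll\ (1+Z)ZM^{-1}\|G\|^2.
\end{equation}
The ratio of the error term to the asserted bound is
\[
N^{-25/64}M^{5/2}Z^{-1/2}\ \le\ N^{-9/64}M^3\ \ll\ 1.\qedhere
\]
\end{proof}

\section{Averaging over Galois Conjugates: Proof of Theorem \ref{thm:main}}\label{sec:main}

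We assume \eqref{eq:range} from now on. We discard the exceptional conductors in \S\ref{sec:conductor} and form the Galois average in \S\ref{sec:average}. Its long part is bounded in \S\ref{sec:long}, its short part is evaluated in \S\ref{sec:short}, and the proof is finished in \S\ref{sec:finish}.

\subsection{Choosing the Conductor}\label{sec:conductor}

Let $S$ be the set of primes that lie in $S_f$ for more than a proportion $(\log N)^{-B-1}$ of the forms $f\in\hkn$. By Lemma \ref{lem:hecke} we have $|S_f|\ll\log N$, so
\begin{equation}\label{eq:S}
|S|\ \ll\ (\log N)^{B+2}\ \le\ Q^{1/40}.
\end{equation}
Write $n_S$ for the largest divisor of $n$ composed of primes in $S$. The second part of the next lemma adapts a classical argument on the multiplicative order of an integer modulo most primes; see \cite{EM}.

\begin{lem}\label{lem:conductor}
All primes $q\in(Q,2Q]$, apart from a proportion $O(\log\log N/\log Q)$, satisfy both
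\begin{equation}\label{eq:good1}
h(q)_S\ \le\ Q^{1/100}
\end{equation}
and
\begin{equation}\label{eq:good2}
\sum_{\fa\in\mathcal B_q}\frac{\tau(|\fa|)}{|\fa|}\ \le\ Q^{-1/20}.
\end{equation}
Here $\mathcal B_q$ is the set of integral ideals $\fa\ne\bar\fa$, prime to $q$ and of norm at most $N$, whose order in $\Cq$ is at most $Q^{2/5}$.
\end{lem}

\begin{proof}
The number of primes $q\in(Q,2Q]$ with $q\equiv\pm1\bmod\ell^j$ is $O(Q\ell^{-j}/\log Q)$ if $\ell^j\le Q^{1/2}$, by the Brun--Titchmarsh inequality. It is $O(Q^{1/2})$ if $\ell^j>Q^{1/2}$, and zero if $\ell^j>2Q+1$. Hence, by \eqref{eq:S} and the bound $\sum_{\ell\in S}\ell^{-1}\log\ell\ll\log(2+|S|)$,
\begin{equation}
\sum_{Q<q\le2Q}\log\,(q^2-1)_S\ \ll\ \frac Q{\log Q}\sum_{\ell\in S}\frac{\log\ell}\ell+|S|\,Q^{1/2}\log Q\ \ll\ \frac{Q\log\log N}{\log Q}.
\end{equation}
By \eqref{eq:hq}, $h(q)$ divides $h_K(q^2-1)$. If \eqref{eq:good1} fails, then $\log\,(q^2-1)_S\gg\log Q$. This happens for a proportion $O(\log\log N/\log Q)$ of the primes.

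Next fix $\fa\ne\bar\fa$ with $|\fa|\le N$, and an integer $m\ge1$. If $\fa$ has order $m$ in $\Cq$, then one of the at most six generators $\alpha$ of $\fa^m$ lies in $\Z+q\mathcal O_K$. So $q$ divides the rational integer $(\alpha-\bar\alpha)/\sqrt{-D}$. This integer is nonzero because $\fa^m\ne\bar\fa^m$, and its absolute value is at most $2N^{m/2}$. There are thus $O(m\log N)$ such primes $q$. At most $\tau(n)$ ideals have norm $n$, so summing over $m\le Q^{2/5}$ gives
\begin{equation}
\sum_{Q<q\le2Q}\ \sum_{\fa\in\mathcal B_q}\frac{\tau(|\fa|)}{|\fa|}\ \ll\ Q^{4/5}\log N\sum_{n\le N}\frac{\tau(n)^2}n\ \ll\ Q^{4/5}(\log N)^5.
\end{equation}
The number of primes for which \eqref{eq:good2} fails is therefore $\ll Q^{17/20}(\log N)^5\le Q^{9/10}$.
\end{proof}

Fix a prime $q\in(Q,2Q]$ satisfying \eqref{eq:good1} and \eqref{eq:good2}. Call $f$ \emph{generic} if every prime of $S_f$ that divides $h(q)$ belongs to $S$. As $h(q)$ has $O(\log N)$ prime factors, the definition of $S$ shows that all but a proportion $O((\log N)^{-B})$ of the forms are generic.

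\subsection{Averaging the Theta Series}\label{sec:average}

Let $\chi$ be a character of $\Cq$ of order $m\ge Q^{2/3}$. Write $m=m_1m_2$ with $m_2=m_S$, and factor $\chi=\chi_1\chi_2$ with $\chi_j$ of order $m_j$. By \eqref{eq:good1}, $m_2\le Q^{1/100}$. Put
\begin{equation}
\mathcal A\ =\ \{a\in(\Z/m\Z)^\times:a\equiv1\bmod m_2\},\qquad G\ =\ \frac1{|\mathcal A|}\sum_{a\in\mathcal A}\theta_{\chi^a}\ =\ \sum_{n\ge1}\rho(n)e(nz).
\end{equation}
With $F_f$ as in \eqref{eq:Ff}, Lemma \ref{lem:integral} gives
\begin{equation}\label{eq:Y}
Y(f)\ :=\ \frac1{2\mathcal L|\mathcal A|}\sum_{a\in\mathcal A}L^{(\nu)}(\tfrac12,f,\chi^a)\ =\ \int_0^\infty F_f(y)V(y)\frac{\dd y}y.
\end{equation}

\begin{lem}\label{lem:criterion}
If $f$ is generic and $Y(f)\ne0$, then $\ord_{s=1/2}L(s,f,\chi)=\nu$.
\end{lem}

\begin{proof}
Identify $(\Z/m\Z)^\times$ with ${\rm Gal}(\Q(\zeta_m)/\Q)$. Then $\mathcal A$ is generated by the inertia groups of the primes dividing $m_1$. These primes divide $h(q)$ and are not in $S$, so they are unramified in $E_f$. Hence $\mathcal A$ fixes the subfield $K_f\cap\Q(\zeta_m)$ of $E_f$, and every element of $\mathcal A$ extends to an automorphism of $\C$ fixing $K_f$. If $L^{(\nu)}(\frac12,f,\chi)$ were zero, Lemma \ref{lem:galois} would make every term of \eqref{eq:Y} zero. So the order is at most $\nu$, and it is at least $\nu$ by the functional equation.
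\end{proof}

We have $\rho(n)=\sum_{|\fa|=n,\,(\fa,q)=1}w(\fa)$, where
\begin{equation}\label{eq:w}
w(\fa)\ =\ \frac1{|\mathcal A|}\sum_{a\in\mathcal A}\chi(\fa)^a\ =\ \chi_2(\fa)\,\frac{\mu(t_\fa)}{\varphi(t_\fa)}
\end{equation}
and $t_\fa$ is the order of the root of unity $\chi_1(\fa)$. Write $\rho=\rho_0+\rho_1$, where $\rho_0$ is the contribution of the ideals with $\fa=\bar\fa$.

\begin{lem}\label{lem:small}
We have $\|G\|^2\ll Q^{-1/2}$ and $\sum_{n\le N}|\rho_1(n)|^2/n\ll Q^{-1/20}(\log N)^4$.
\end{lem}

\begin{proof}
The newforms $\theta_{\chi^a}$ and $\theta_{\chi^b}$ are orthogonal unless $a\equiv\pm b\bmod m$. So Lemma \ref{lem:norms} gives $\|G\|^2\ll(\log Q)^2/\varphi(m_1)$. The first bound follows, as $m_1\ge Q^{2/3-1/100}$.

The order of $\fa$ in $\Cq$ is at most $t_\fa m_2|\ker\chi|$, and $|\ker\chi|=h(q)/m\ll Q^{1/3}$. If this order exceeds $Q^{2/5}$, then $t_\fa\gg Q^{2/5-1/3-1/100}\ge Q^{1/20}$. In that case \eqref{eq:w} gives $|w(\fa)|^2\ll t_\fa^{-1}\ll Q^{-1/20}$. For $\fa\in\mathcal B_q$ we use $|w(\fa)|\le1$. By the Cauchy--Schwarz inequality,
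\[
\sum_{n\le N}\frac{|\rho_1(n)|^2}n\ \ll\ Q^{-1/20}\sum_{n\le N}\frac{\tau(n)^2}n+\sum_{\fa\in\mathcal B_q}\frac{\tau(|\fa|)}{|\fa|},
\]
and \eqref{eq:good2} gives the second bound.
\end{proof}

\subsection{Handling the Long Sums}\label{sec:long}

Let $Y_2(f)$ be the part of the integral in \eqref{eq:Y} with $y<N^{-1/2}$.

\begin{lem}\label{lem:long}
We have $\av{|Y_2(f)|^2}\ll Q^{-1/2}(\log N)^5$.
\end{lem}

\begin{proof}
Consider the intervals $[\frac1{2X},\frac1X)$ with $X=2^jN^{1/2}\le N^{3/2}$ and $j\ge0$. On such an interval \eqref{eq:V1} gives $V(y)\ll(1+X/(NM))^{-1}$. By Theorem \ref{thm:meansquare} and Lemma \ref{lem:small}, its contribution has mean square $O(Q^{-1/2}(\log N)^3)$. There are $O(\log N)$ intervals, and we add their contributions by Minkowski's inequality.

The remaining $y$ are less than $N^{-3/2}$. Trivially $F_f(y)\ll y^{-1}$, so by \eqref{eq:V1} they contribute $O((NM)^{10}N^{-27/2})=O(N^{-3})$ for every $f$.
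\end{proof}

\subsection{Evaluating the Short Sums}\label{sec:short}

The rest of \eqref{eq:Y} is
\begin{equation}
\sum_{n\ge1}\frac{\lambda_f(n)\rho(n)}{\sqrt n}\,W(n),\qquad\text{where}\quad W(n)\ =\ \int_{n/\sqrt N}^\infty\kappa(t)\,V(t/n)\frac{\dd t}t.
\end{equation}
By \eqref{eq:V2}, in the range of integration $V(t/n)$ is both $O(\log(2+t))$ and $1+O((\log2n+|\log t|)/\log N)$. Also $\int_0^\infty\kappa(t)\dd t/t=1$ by \eqref{eq:mellin}, and the part of this integral with $t<n/\sqrt N$ is $\ll\min(1,n/\sqrt N)\ll\log2n/\log N$. Hence, for all $n\ge1$,
\begin{equation}\label{eq:W}
W(n)\ \ll\ e^{-n/\sqrt N},\qquad W(n)\ =\ 1+O\left(\frac{\log2n}{\log N}\right).
\end{equation}
The first bound allows us to truncate the sum, and we obtain
\begin{equation}\label{eq:split}
Y(f)\ =\ Y_0(f)+Y_1(f)+Y_2(f)+O(N^{-1}),
\end{equation}
where
\begin{equation}
Y_j(f)\ =\ \sum_{n\le N^{3/5}}\frac{\lambda_f(n)\rho_j(n)}{\sqrt n}\,W(n)\qquad(j=0,1).
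\end{equation}
Lemmas \ref{lem:sieve} and \ref{lem:small} give
\begin{equation}\label{eq:Y1}
\av{|Y_1(f)|^2}\ \ll\ Q^{-1/20}(\log N)^7.
\end{equation}

\begin{lem}\label{lem:mainterm}
There is a constant $c>0$, depending only on $K$ and $B$, such that for all $f\in\hkn$ apart from a proportion $O((\log N)^{-B})$ we have
\begin{equation}
Y_0(f)\ \ge\ \frac c{\log\log N}
\end{equation}
simultaneously for every $\chi$ of order at least $Q^{2/3}$.
\end{lem}

\begin{proof}
An integral ideal $\fa=\bar\fa$ prime to $q$ is uniquely of the form $b\fd$. Here $b$ is a positive integer prime to $q$, and $\fd$ is a product of distinct ramified primes, with squarefree norm $d\mid D$. Then $\chi(\fa)=\chi(\fd)=\pm1$ is rational, so $w(\fa)=\chi(\fd)$. Thus
\begin{equation}\label{eq:Y0}
Y_0(f)\ =\ \sum_{\fd}\chi(\fd)\sum_{\substack{db^2\le N^{3/5}\\(b,q)=1}}\frac{\lambda_f(db^2)}{b\sqrt d}\,W(db^2).
\end{equation}
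This depends on $\chi$ only through the signs $\chi(\fp)$ at the ramified primes. There are $O(1)$ choices for them, so we may fix one choice.

Let $R=(\log N)^{B+4}$, so that $D<R<q$. The terms in which $b$ has a prime factor greater than $R$ have $b>R$. By Lemma \ref{lem:sieve} their sum has mean square $O((\log N)^3/R)=O((\log N)^{-B-1})$. By Chebyshev's inequality this sum is at most $(\log N)^{-1/2}$ in absolute value, apart from a proportion $O((\log N)^{-B})$ of the forms.

The other integers $b$ are $R$-smooth, and so are prime to $qN$. For them we replace $W$ by $1$ and drop the condition $db^2\le N^{3/5}$. By \eqref{eq:W} the error is
\begin{equation}
\ll\ \frac1{\log N}\sum_{b\ R\text{-smooth}}\frac{\tau(b^2)\log2b}b\ \ll\ \frac{\log R}{\log N}\sum_{b\ R\text{-smooth}}\frac{\tau(b^2)}{b^{1-1/\log R}}\ \ll\ \frac{(\log R)^4}{\log N}.
\end{equation}
What remains is an Euler product. Put $\delta_p=\chi(\fp)$ if $p\mid D$ and $\fp^2=(p)$, and $\delta_p=0$ otherwise. Taking the even and odd parts of $\sum_j\lambda_f(p^j)x^j=(1-\lambda_f(p)x+x^2)^{-1}$ at $x=p^{-1/2}$, we find that the product is
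\begin{equation}
\prod_{p\le R}\frac{1+p^{-1}+\delta_p\lambda_f(p)p^{-1/2}}{(1+p^{-1})^2-\lambda_f(p)^2p^{-1}}.
\end{equation}
Since $-2\le\lambda_f(p)\le2$, the factor at $p$ is at least $(1+p^{-1})^{-1}$ if $\delta_p=0$, and at least $(1+p^{-1/2})^{-2}$ if $\delta_p=\pm1$. By Mertens' theorem the product is $\gg1/\log R$. This dominates both errors and proves the lemma.
\end{proof}

\subsection{Completing the Proof}\label{sec:finish}

The form $G$, and with it each $Y_j$, is determined by $\chi_2$ and by the cyclic group generated by $\chi_1$. There are at most $h(q)_S\le Q^{1/100}$ choices for $\chi_2$. By \S\ref{sec:notation} there are $O(Q^\epsilon)$ choices for the cyclic group. So $O(Q^{1/40})$ forms $G$ arise as $\chi$ varies.

Let $c$ be as in Lemma \ref{lem:mainterm}. By Lemma \ref{lem:long}, \eqref{eq:Y1} and Chebyshev's inequality, the proportion of $f$ for which
\begin{equation}
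|Y_1(f)|+|Y_2(f)|\ \ge\ \frac c{2\log\log N}
\end{equation}
for at least one of these $G$ is
\begin{equation}
\ll\ Q^{1/40}\cdot Q^{-1/20}(\log N)^7(\log\log N)^2\ \ll\ Q^{-1/40}(\log N)^8\ \le\ (\log N)^{-B}.
\end{equation}
The last step uses \eqref{eq:range}. Discard these forms, the exceptions in Lemma \ref{lem:mainterm}, and the forms that are not generic. Together they make up a proportion $O((\log N)^{-B})$ of $\hkn$. For every remaining $f$ and every $\chi$ of order at least $Q^{2/3}$, equation \eqref{eq:split} gives $Y(f)>0$. Lemma \ref{lem:criterion} now proves Theorem \ref{thm:main}. \qed

\begin{rek}
The restriction to $k=2$ for split $N$ entered only through Lemma \ref{lem:galois}. In higher weight the argument still gives $Y(f)>0$ for the same $f$ and $\chi$, so $L(s,f,\chi^a)$ has a simple central zero for at least one $a\in\mathcal A$.
\end{rek}

\begin{rek}
The proportion $\log\log N/\log Q$ of exceptional conductors comes from \eqref{eq:good1}; condition \eqref{eq:good2} fails for only $O(Q^{9/10})$ primes. It reflects the possibility, which we cannot exclude, that the Hecke fields of many forms of level $N$ contain the real cyclotomic fields of all prime conductors up to about $\log N$.
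\end{rek}

\section{The rank of $J_0(N)$ over ring class fields}\label{sec:rank}

We deduce Corollary \ref{cor:rank}. As $N$ is prime, $\dim J_0(N)=|H_2^\ast(N)|$; also $[K[q]:K]=h(q)$. The $L$-function of $J_0(N)$ over $K[q]$, normalized to have center $\frac12$, is the product of the $L(s,f,\chi)$ over all $f\in H_2^\ast(N)$ and all characters $\chi$ of $\Cq$. Its order at the center is therefore
\begin{equation}
\sum_{f\in H_2^\ast(N)}\ \sum_\chi\ \ord_{s=1/2}L(s,f,\chi).
\end{equation}
The characters of order less than $Q^{2/3}$ make up a proportion $O(Q^{-1/4})=O((\log N)^{-B})$ of all $\chi$. By Theorem \ref{thm:main}, the summand is $\nu$ for all but a proportion $O((\log N)^{-B})$ of the pairs $(f,\chi)$. Each $L(s,f,\chi)$ is entire of degree four and conductor $O(N^3)$, so every summand is $O(\log N)$ by \cite[Proposition 5.7]{IK}. This proves the asymptotic formula.

If $N$ splits, then \eqref{eq:GZ} shows that $P_{f,\chi}\ne0$ for all but a proportion $O((\log N)^{-B})$ of the pairs. These vectors lie in distinct joint eigenspaces of the Hecke algebra and ${\rm Gal}(K[q]/K)$ on $J_0(N)(K[q])\otimes\C$. They are therefore linearly independent, which gives the lower bound for the rank. \qed

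\appendix

\section{Bounding a Weight One Form Pointwise}

\begin{lem}\label{lem:sup}
Let $G\in S_1(\Gamma_0(M),\eta)$. For $\gamma\in\SL_2(\Z)$ and $z=x+iy$ with $y\ge\sqrt3/2$,
\begin{equation}
|\tG(\gamma z)|\ \ll\ M^{1/2}\,y\,e^{-2\pi y/M}\,\|G\|.
\end{equation}
In particular, $\sup|\tG|\ll M^{3/2}\|G\|$.
\end{lem}

\begin{proof}
Let $(c,d)$ be the bottom row of $\gamma$ and put $g(z)=(cz+d)^{-1}G(\gamma z)$, so that $|\tG(\gamma z)|=y^{1/2}|g(z)|$. Let $\Omega$ be the Euclidean disc of radius $\frac12$ about $z$. Its points have imaginary part $\asymp y$ and greater than $\frac13$, so $\Omega$ is covered by $O(1)$ fundamental domains for $\SL_2(\Z)$. By the mean value inequality,
\begin{equation}
y|g(z)|^2\ \ll\ y^2\iint_\Omega v\,|g(u+iv)|^2\,\frac{\dd u\dd v}{v^2}\ \ll\ y^2M\|G\|^2.
\end{equation}
This proves the lemma for $y\le M$, and shows that $|g|\ll M\|G\|$ on the line $y=M$. Now $g$ is a power series in $e(z/M)$ without constant term. For $y\ge M$, Schwarz's lemma gives $|g(z)|\ll e^{-2\pi y/M}M\|G\|$, and $y^{1/2}M\le M^{1/2}y$.
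\end{proof}

\section{Two Decorrelation Estimates}

The first estimate is the equidistribution of Hecke correspondences, in its usual $L^2$ form.

\begin{lem}\label{lem:mixing}
Let $N\nmid M$ be prime, and let $A,A^\ast\in L^2(\Gamma(M)\backslash\uh)$. Then
\begin{equation}
\left|\mean\big(A(z)A^\ast(Nz)\big)-\mean(A)\mean(A^\ast)\right|\ \le\ 2N^{-25/64}\|A\|\,\|A^\ast\|.
\end{equation}
\end{lem}

\begin{proof}
The substitution $z\mapsto Mz$ preserves means and commutes with $z\mapsto Nz$. It turns $A$ and $A^\ast$ into functions invariant under $\Gamma=\Gamma_0(M^2)\cap\Gamma_1(M)$. We may then replace $A^\ast(Nz)$ by its average over the $N+1$ cosets of $\Gamma\cap\Gamma_0(N)$ in $\Gamma$. This average is $(N+1)^{-1}TA^\ast$, where $T$ is the unnormalized Hecke operator at $N$ composed with a diamond operator.

The operator $T$ multiplies constants by $N+1$ and preserves their orthogonal complement. Since $\Gamma$ is a congruence subgroup, this complement consists of the cuspidal and the continuous spectrum. On the continuous spectrum $T$ has norm at most $2N^{1/2}$. On the cuspidal spectrum it has norm at most $2N^{1/2+7/64}$, by the theorem of Kim and Sarnak \cite[Appendix 2]{Kim}. The lemma follows.
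\end{proof}

\begin{lem}\label{lem:quasirandom}
Let $M=Dq^2$ with $q\nmid2D$ prime, and let $G$ lie in the new subspace of $S_1(\Gamma_0(M),\eta)$. For any vector $v$ in a finite dimensional unitary representation of $\mathcal G=\SL_2(\Z/M\Z)$, written on the right,
\begin{equation}
\left|\frac1{|\mathcal G|}\sum_{\gamma\in\mathcal G}(\tG|\gamma,\tG)\,(v\gamma,v)\right|\ \le\ \frac2{q^2-1}\,\|G\|^2\|v\|^2.
\end{equation}
\end{lem}

\begin{proof}
Let $\mathcal N$ be the image of $\Gamma(Dq)$ in $\mathcal G$. It is a normal subgroup, isomorphic to the additive group $\mathfrak{sl}_2(\F_q)$. The average of $G$ over $\mathcal N$ is its orthogonal projection to the $\mathcal N$-invariant forms. This average has character $\eta$ on $\Gamma_0(M)\Gamma(Dq)=\Gamma_0(Dq)$, so it is an oldform. It is therefore orthogonal to $G$, and hence is zero. As $\mathcal N$ is normal, the span of the translates $\tG|\gamma$ contains no nonzero $\mathcal N$-invariant vector.

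An irreducible constituent of this span thus restricts to a sum of nontrivial characters of $\mathcal N$, and the set of these characters is stable under conjugation. The trace form identifies them with nonzero elements of $\mathfrak{sl}_2(\F_q)$. The centralizer of such an element in $\SL_2(\F_q)$ has order $q-1$, $q+1$ or $2q$. So each orbit has at least $(q^2-1)/2$ elements, and each constituent has dimension at least $(q^2-1)/2$.

Write $\tG=\sum_iG_i$ and $v=\sum_jv_j$ according to orthogonal decompositions into irreducible subspaces. Then $(\tG|\gamma,\tG)=\sum_i(G_i|\gamma,G_i)$ and $(v\gamma,v)=\sum_j(v_j\gamma,v_j)$. By Schur orthogonality, the average of $(G_i|\gamma,G_i)(v_j\gamma,v_j)$ vanishes unless the two subspaces are contragredient. If they are, its absolute value is at most $\|G_i\|^2\|v_j\|^2$ divided by their common dimension. Summing over $i$ and $j$ completes the proof.
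\end{proof}

\end{document}
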